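\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\As}{\mathscr{A}}
\newcommand{\Bs}{\mathscr{B}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Xs}{\mathscr{X}}
\newcommand{\Ys}{\mathscr{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Gf}{\mathcal{G}}
\newcommand{\Ek}{\mathbb{E}_k}
\newcommand{\Pk}{\mathbb{P}_k}
\newcommand{\Conn}{\mathsf{Conn}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\NC}{\mathsf{NC}^1}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\pto}{\rightharpoonup}
\newcommand{\EF}{Ehrenfeucht-Fra\"{i}ss\'{e}}

\begin{document}

\title{From Power to Structure:\\ Homomorphism Preservation as a Complexity Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
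\maketitle

\begin{abstract}
Rossman's homomorphism preservation theorem says that a first-order property of finite structures which is closed under homomorphisms is existential positive. We show that behind this theorem lies a dichotomy in which definability plays no part. \emph{Every} homomorphism-closed class of finite structures is either closed under the \EF\ comonad at some level, and hence existential positive, or is hard for bounded-distance undirected connectivity at every distance. Rossman's theorem therefore extends from first-order logic to the whole of non-uniform $\NC$, unless undirected connectivity has formulas of size $n^{o(\log n)}$. The dichotomy covers all Datalog queries, and constraint satisfaction problems over arbitrary infinite templates. We also prove a companion result for the pebbling comonad: under the Exponential Time Hypothesis, a polynomial-time class axiomatized by existential positive sentences can be so axiomatized with boundedly many variables.
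\end{abstract}

\section{Introduction}

Abramsky and Shah \cite{AS}, building on \cite{ADW}, proposed game comonads as a meeting point for two traditions in logic in computer science. They call these Structure, meaning semantics, and Power, meaning expressiveness and complexity. One direction of travel between the two is well understood: a comonad determines a fragment of logic, and the fragment comes with an efficient evaluation algorithm.

In this paper we travel in the opposite direction. We start from a property of which we know only that it is closed under homomorphisms and cheap to compute, and deduce that it is governed by a game comonad.

\subsection*{The setting}

Fix a finite relational vocabulary. A class $\KK$ of finite structures is \emph{homomorphism-closed} if $\As\in\KK$ and $\As\to\Bs$ imply $\Bs\in\KK$. The simplest examples are defined by existential positive first-order sentences, that is, by unions of conjunctive queries; we call these classes \emph{existential positive}. Every Datalog query is homomorphism-closed. So is the class of unsatisfiable instances of a constraint satisfaction problem, whatever the template. In general, such a class need not be decidable.

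\subsection*{Preservation and hardness}

Rossman \cite{Ros08} proved that every first-order definable homomorphism-closed class is existential positive, generalizing results for Datalog \cite{AG} and for finite templates \cite{Ats}. He later gave a proof from lower bounds for constant-depth circuits \cite{Ros17}, and a version preserving quantifier rank \cite{Ros25}. Preservation theorems are studied comonadically in \cite{AR}.

A separate line of work shows that queries which are not first-order are computationally hard. Larose and Tesson \cite{LT} proved that constraint satisfaction over a finite template is first-order or logspace-hard. Dorochko and Wrona \cite{DW} extended this to first-order expansions of finitely bounded homogeneous model-complete cores. These proofs depend on the template. For a general class, the known reduction \cite{Ros17} starts from a member which is minimal in the homomorphism order. But a class may have no minimal members at all, as the non-bipartite graphs show. We shall give a method which needs neither a template nor a minimal member.

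\subsection*{Main Results}

The promise problem $\Conn_d$ takes as input an undirected graph with layers $0,\dots,d$ of $n$ vertices each, and edges only between consecutive layers. It must accept if some path meets each layer exactly once. It must reject if layer $0$ is not connected to layer $d$ at all. We write $\Conn_d\le\KK$ if this problem reduces to $\KK$ by a monotone, quantifier-free reduction which produces structures with $O(n)$ elements. The precise form of the reductions is given in Section~\ref{sec:red}.

\begin{theorem}\label{thm:EF}
For every homomorphism-closed class $\KK$, exactly one of the following holds:
\begin{enumerate}
\item $\KK$ is closed under the \EF\ comonad $\Ek$ for some $k$. Equivalently, $\KK$ is existential positive.
\item $\Conn_d\le\KK$ for every $d\ge1$.
\end{enumerate}
If $\Conn_d\not\le\KK$, then (1) holds with $k=d^2$.
\end{theorem}

Since the reductions have linear size, a polynomial bound for a class of the second kind gives a polynomial bound for $\Conn_d$ \emph{whose exponent does not depend on $d$}. Repeated squaring gives formulas of size $n^{O(\log d)}$ for $\Conn_d$, and $n^{O(\log n)}$ for connectivity. The second bound is optimal for monotone formulas \cite{KW}. Whether these bounds are optimal for general formulas is a long-standing open problem; see \cite{HR}.

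\begin{corollary}\label{cor:NC}
Assume that undirected $s$--$t$ connectivity does not have Boolean formulas of size $n^{o(\log n)}$. Then a homomorphism-closed class is in non-uniform $\NC$ if and only if it is existential positive.
\end{corollary}

Thus, under this assumption, nothing is added to the homomorphism-closed fragment of first-order logic by counting, threshold gates, regular quantifiers or arbitrary built-in relations, even in combination. A Datalog query in $\NC$ is a union of conjunctive queries. A constraint satisfaction problem in $\NC$, over a template of any cardinality, has a finite set of obstructions. The assumption cannot be removed without separating logspace from $\NC$, since connectivity is itself homomorphism-closed.

For polynomial time, the natural counterpart of $\Ek$ is the pebbling comonad $\Pk$. Here a further condition is needed. Unsolvability of linear equations modulo $2$ is homomorphism-closed and in polynomial time, but it is not preserved by the existential pebble game \cite{FV}. We call $\KK$ \emph{positively axiomatizable} if it is the class of finite models of a possibly infinite set of existential positive sentences. This holds for greatest fixed points of existential positive operators. It also holds for every existential second-order sentence which is preserved under homomorphisms on all structures (Proposition~\ref{prop:ESO}). We write $\Sub(G)$ for the coloured subgraph problem with pattern $G$.

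\begin{theorem}\label{thm:P}
For every positively axiomatizable class $\KK$, exactly one of the following holds:
\begin{enumerate}
\item For some $k$, $\KK$ is axiomatized by existential positive sentences with $k$ variables. In particular, $\KK$ is closed under the coKleisli morphisms of $\Pk$.
\item $\Sub(G)\le\KK$ for graphs $G$ of arbitrarily large tree-width.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:P}
Let $\KK$ be positively axiomatizable.
\begin{enumerate}
\item If $\KK$ is in polynomial time and the Exponential Time Hypothesis holds, then case (1) of Theorem~\ref{thm:P} holds.
\item If $\KK$ is definable in finite-variable infinitary logic with counting, then case (1) holds unconditionally.
\item If $\KK$ is in logspace, then it is existential positive, unless directed reachability has branching programs of size $n^{o(\log n)}$.
\end{enumerate}
\end{corollary}

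The classifications of Grohe \cite{Gro}, Chen \cite{Chen} and Chen and M\"uller \cite{CM} concern families of queries, with the query given as part of the input. Corollary~\ref{cor:P} is an analogue for a single query with infinitely many axioms. An algorithm for such a query need not decide any one of its axioms.

\section{Game Comonads and Reductions}\label{sec:red}

Structures are non-empty, and finite unless we say otherwise. We write $A$ for the universe of $\As$, $r$ for the largest arity in the vocabulary, and $[n]$ for $\{1,\dots,n\}$. Substructures need not be induced. In the Gaifman graph $\Gf(\As)$, two distinct elements are adjacent if they occur together in a tuple of some relation. A \emph{walk} is a sequence of elements in which consecutive terms are equal or adjacent. With this convention, homomorphisms send walks to walks.

\subsection{The comonads}

We recall the definition of $\Ek$ from \cite{AS}. The elements of $\Ek\As$ are the non-empty sequences over $A$ of length at most $k$. A tuple of sequences is in a relation $R$ if the sequences are pairwise comparable in the prefix order and their last entries form a tuple of $R^{\As}$. Taking the last entry gives the counit $\varepsilon:\Ek\As\to\As$. We say that $\KK$ is \emph{closed under $\Ek$} if $\As\in\KK$ implies $\Ek\As\in\KK$.

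We use two standard facts.
\begin{itemize}
\item If $\Ek\As\to\Bs$, then every existential positive sentence of quantifier rank at most $k$ true in $\As$ is true in $\Bs$. The same holds for $\Pk$ and sentences with $k$ variables \cite{ADW,AS}. This is all we need to know about $\Pk$.
\item The \emph{canonical query} of $\Fs$ is the conjunctive query which holds in $\Bs$ iff $\Fs\to\Bs$. It can be written with quantifier rank at most $k$ if $\Gf(\Fs)$ has tree-depth at most $k$ \cite{Ros08}. It can be written with $k$ variables if $\Gf(\Fs)$ has tree-width less than $k$ \cite{DKV}.
\end{itemize}

\begin{proposition}\label{prop:def}
A homomorphism-closed class $\KK$ is closed under $\Ek$ iff it is defined by an existential positive sentence of quantifier rank at most $k$.
\end{proposition}
\begin{proof}
If $\KK$ is closed under $\Ek$, then $\Bs\in\KK$ iff $\Ek\As\to\Bs$ for some $\As\in\KK$. Each $\Ek\As$ has tree-depth at most $k$, so $\KK$ is defined by a disjunction of conjunctive queries of rank at most $k$. Up to equivalence there are only finitely many of these. For the converse, apply the first fact to the identity map of $\Ek\As$.
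\end{proof}

\subsection{The reductions}

Let $G$ be a graph with vertex set $V$. An \emph{instance over $G$} of size $n\ge 1$ is a graph $H$ on $V\times[n]$ in which $(u,i)$ and $(v,j)$ can be adjacent only if $uv$ is an edge of $G$. A \emph{solution} is a map $z:V\to[n]$ such that $(u,z(u))$ and $(v,z(v))$ are adjacent for every edge $uv$ of $G$. We consider two problems.
\begin{itemize}
\item In $\Sub(G)$, an instance is positive if it has a solution, and negative otherwise.
\item In $\Conn_d$, the graph $G$ is the path on $\{0,\dots,d\}$. An instance is positive if it has a solution. It is negative if no path of $H$ joins $\{0\}\times[n]$ to $\{d\}\times[n]$.
\end{itemize}

Our reductions are a variant of the blow-up used in \cite{Gro,Ros17}. Given a structure $\Xs$, a partial function $f:X\pto V$ and an instance $H$ over $G$, we define $\Xs\otimes_fH$ as follows. Its elements are the pairs $(x,i)$ with $f(x)$ defined and $i\in[n]$, and the pairs $(x,*)$ with $f(x)$ undefined. A tuple is in $R$ if its first components form a tuple of $R^{\Xs}$, and any two of its entries $(x,i)$, $(x',i')$ with $f(x)$ and $f(x')$ defined satisfy:
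\begin{itemize}
\item if $f(x)=f(x')$, then $i=i'$;
\item if $f(x)f(x')$ is an edge of $G$, then $(f(x),i)$ and $(f(x'),i')$ are adjacent in $H$.
\end{itemize}
The first projection $\Xs\otimes_fH\to\Xs$ is a homomorphism. The universe depends on $H$ only through $n$, and has at most $|X|n$ elements. Each atomic fact is a constant, or a conjunction of at most $r^2$ edge variables of $H$.

For either of our problems $P$, we write $P\le\KK$ if there are $\Xs$ and $f$ such that $\Xs\otimes_fH$ is in $\KK$ for all positive $H$, and outside $\KK$ for all negative $H$. The failure of all these reductions is a closure property of $\KK$.

\begin{proposition}\label{prop:step}
Let $\KK$ be homomorphism-closed, with $P\not\le\KK$. For every $\Xs\in\KK$ and $f:X\pto V$, there is a negative instance $H$ with $\Xs\otimes_fH\in\KK$.
\end{proposition}
\begin{proof}
A solution $z$ of $H$ gives a homomorphism $\Xs\to\Xs\otimes_fH$, sending $x$ to $(x,z(f(x)))$ or to $(x,*)$. So every positive instance is sent into $\KK$. Since $(\Xs,f)$ is not a reduction, some negative instance is sent into $\KK$ too.
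\end{proof}

The resulting structure is again in $\KK$, so this step can be repeated any finite number of times. The structures may become enormous, but their size affects only the constant factor in the next reduction.

\section{The \EF\ comonad and formula size}

We shall use Proposition~\ref{prop:step} to cover a member $\As$ of $\KK$ by another member in which certain walks have been cut. Doing this twice produces a cover which factors through $\Ek\As$.

\subsection{Thin homomorphisms}

Fix $d\ge1$. Let $\pi:\Xs\to\As$ be a homomorphism, and let $f:A\pto\{0,\dots,d\}$. An \emph{$f$-crossing} is a walk $x_0,\dots,x_m$ in $\Xs$ along which $f\pi$ is defined, changes by at most $1$ at each step, starts at $0$ and ends at $d$. We say that $\pi$ is \emph{$d$-thin} if there is no $f$-crossing for any $f$.

\begin{proposition}\label{prop:thin}
Let $\KK$ be homomorphism-closed, with $\Conn_d\not\le\KK$. For every $\As\in\KK$ there is a $d$-thin homomorphism $\Xs\to\As$ with $\Xs\in\KK$.
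\end{proposition}
\begin{proof}
Start from the identity of $\As$, and treat the finitely many functions $f:A\pto\{0,\dots,d\}$ in turn. Suppose we have reached $\pi:\Xs\to\As$ with $\Xs\in\KK$, and that $f$ is the next function. Proposition~\ref{prop:step} gives a negative instance $H$ with $\Xs':=\Xs\otimes_{f\pi}H\in\KK$. We replace $\pi$ by the composite $\Xs'\to\Xs\to\As$.

Suppose that $(x_0,i_0),\dots,(x_m,i_m)$ were an $f$-crossing in $\Xs'$. By the definition of $\otimes$, consecutive terms of the sequence $(f\pi(x_t),i_t)_{t\le m}$ would be equal or adjacent in $H$. This would connect layer $0$ to layer $d$, whereas $H$ is negative. So $\Xs'$ has no $f$-crossing. Nor does it have a $g$-crossing for a function $g$ treated earlier, since that would project to a $g$-crossing in $\Xs$.
\end{proof}

\subsection{Factoring through the comonad}

The following purely combinatorial result is the heart of the paper.

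\begin{theorem}\label{thm:factor}
If $\rho:\Ys\to\Xs$ and $\pi:\Xs\to\As$ are both $d$-thin, then $\pi\rho$ factors through the counit $\varepsilon:\Ek\As\to\As$, where $k=d^2$.
\end{theorem}
\begin{proof}
We regard the elements of $A$ as \emph{colours}. The colour of $x\in X$ is $\pi(x)$, and the colour of $y\in Y$ is $\pi\rho(y)$. For $J\subseteq A$, let $X-J$ and $Y-J$ be the subgraphs of $\Gf(\Xs)$ and $\Gf(\Ys)$ induced on the elements whose colour is not in $J$. We use the same notation for subsets of $Y$. Note that $\rho$ sends walks in $Y-J$ to walks in $X-J$.

\medskip\noindent\emph{Step 1: short walks.} We claim that
\begin{quote}
(A) if $y$ and $y'$ lie in the same component of $Y-J$, then $X-J$ contains a walk from $\rho(y)$ to $\rho(y')$ with at most $d$ terms.
\end{quote}
For $x$ in $X-J$, let $g(x)$ be the minimum of $d$ and the distance from $\rho(y)$ to $x$ in $X-J$. Leave $g$ undefined elsewhere. Along a walk from $y$ to $y'$ in $Y-J$, the function $g\rho$ starts at $0$ and changes by at most $1$ at each step. Since $\rho$ is $d$-thin, it cannot end at $d$. So the distance from $\rho(y)$ to $\rho(y')$ is at most $d-1$, proving (A).

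\medskip\noindent\emph{Step 2: height.} For a non-empty connected set $C\subseteq Y$, define recursively
\[
\hgt(C)\;=\;1+\min_{a}\ \max_{C'}\ \hgt(C'),
\]
where $a$ ranges over the colours occurring in $C$, $C'$ ranges over the components of $C-\{a\}$, and an empty maximum is $0$. This is the recursion for tree-depth, except that a whole colour is deleted at each step. We have:
\begin{quote}
(B) if $\hgt(C)>|J|$, then $C-J$ has a component of height at least $\hgt(C)-|J|$.
\end{quote}
To see this, delete the colours of $J$ one at a time, passing each time to a component of greatest height. A colour which does not occur in the current set changes nothing. One which does occur lowers the height by at most $1$.

\medskip\noindent\emph{Step 3: every component of $\Gf(\Ys)$ has height at most $d^2$.} Suppose that a component $C_1$ has $\hgt(C_1)>d^2$. Choose $y_1\in C_1$, and let $W_0$ be the one-term walk $\rho(y_1)$. We shall construct further walks $W_1,\dots,W_d$ in $\Xs$. Write
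\[
J_j\;=\;\text{the set of colours occurring on } W_0,\dots,W_{j-2},
\]
so that $J_1=\varnothing$. Along with the walks we construct components $C_j$ of $Y-J_j$ with $\hgt(C_j)>d^2-|J_j|$, and elements $y_j\in C_j$.

Let $1\le j\le d$. Suppose that $C_j$, $y_j$ and $W_0,\dots,W_{j-1}$ have been constructed, each walk having at most $d$ terms. Then $J_{j+1}$ is already determined, and $|J_{j+1}|\le jd\le d^2$. Applying (B) to $C_j$ and $J_{j+1}\setminus J_j$ gives a component $C_{j+1}\subseteq C_j$ of $Y-J_{j+1}$ with $\hgt(C_{j+1})>d^2-|J_{j+1}|$. Choose $y_{j+1}\in C_{j+1}$. Both $y_j$ and $y_{j+1}$ lie in $C_j$. So by (A) there is a walk $W_j$ in $X-J_j$ from $\rho(y_j)$ to $\rho(y_{j+1})$, with at most $d$ terms.

Now let $f(a)$ be the least $j$ such that the colour $a$ occurs on $W_j$, if there is one. For $j\ge1$, the walk $W_j$ avoids the colours in $J_j$, so $f\pi$ takes only the values $j-1$ and $j$ on it. Hence $f\pi$ changes by at most $1$ at each step of the concatenated walk $W_1\cdots W_d$. This walk starts at $\rho(y_1)$, which lies on $W_0$ and so has value $0$. It ends at $\rho(y_{d+1})$, whose colour is not in $J_{d+1}$, and which therefore has value $d$. We have found an $f$-crossing, contradicting the thinness of $\pi$.

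\medskip\noindent\emph{Step 4: the factorization.} From each component of $\Gf(\Ys)$, delete a colour attaining the minimum in the definition of its height. Continue in the same way in each of the resulting components. For $y\in Y$, let $s(y)$ be the sequence of colours deleted from the successive components containing $y$, up to the step at which $y$ itself is deleted. By Step~3, $s(y)$ has length at most $d^2$. Its last entry is the colour of $y$.

Two adjacent elements remain in a common component until one of them is deleted, so their sequences are comparable in the prefix order. Thus $s$ sends each tuple of $R^{\Ys}$ to a tuple of pairwise comparable sequences. Their last entries form a tuple of $R^{\As}$, because $\pi\rho$ is a homomorphism. So $s:\Ys\to\Ek\As$ is a homomorphism, and $\varepsilon s=\pi\rho$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:EF}]
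Suppose that $\Conn_d\not\le\KK$, and let $\As\in\KK$. Two applications of Proposition~\ref{prop:thin} give $d$-thin homomorphisms $\Ys\to\Xs\to\As$ with $\Xs,\Ys\in\KK$. By Theorem~\ref{thm:factor}, $\Ys\to\Ek\As$ for $k=d^2$. Hence $\Ek\As\in\KK$. The two forms of (1) are equivalent by Proposition~\ref{prop:def}.

It remains to show that (1) and (2) are incompatible. Let $\KK$ be defined by a union of conjunctive queries with at most $m$ atoms each, and let $d>mr^2$. If $\Xs\otimes_fH\in\KK$, then this is witnessed by at most $m$ tuples, which depend on fewer than $d$ edges of $H$. Deleting all other edges leaves a negative instance which is still sent into $\KK$. So $\Conn_d\not\le\KK$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NC}]
Existential positive classes are in $\AC$, and hence in $\NC$. Conversely, suppose that $\KK$ is homomorphism-closed, is not existential positive, and has formulas of size $O(N^c)$ on structures with $N$ elements. Substitute the reductions given by Theorem~\ref{thm:EF} into these formulas. For every $d\ge2$ we obtain formulas for $\Conn_d$ of size at most $b_dn^c$, where $b_d$ is a constant.

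Let $\Gamma$ be an undirected graph on $[n]$. For $s<t$, form an instance of $\Conn_d$ by joining $(j,u)$ to $(j+1,v)$ whenever $u$ and $v$ are equal or adjacent in $\Gamma$. Then delete the edges at $(0,u)$ for $u\ne s$, and at $(d,v)$ for $v\ne t$. The instance is positive if $s$ and $t$ are at distance at most $d$. It is negative if they lie in different components.

Let $\Gamma'$ be the graph in which $s$ and $t$ are adjacent when the formula accepts this instance. Then $\Gamma'$ has the same components as $\Gamma$, and vertices at distance $\ell$ in $\Gamma$ are at distance at most $\lceil\ell/d\rceil$ in $\Gamma'$. After $\lceil\log_dn\rceil$ rounds of this operation, every component is a clique. By substitution, connectivity has formulas of size
\[
(b_dn^c)^{\lceil\log_dn\rceil}\;=\;n^{(c/\log d)\log n\,+\,O_d(1)} .
\]
Since $d$ is arbitrary and $c$ is fixed, its formula size is $n^{o(\log n)}$.
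\end{proof}

Wherever the required lower bound is known, the conclusion is unconditional.
\begin{itemize}
\item \emph{Monotone formulas.} All the substitutions above are monotone, and undirected connectivity needs monotone formulas of size $n^{\Omega(\log n)}$ \cite{KW}. So a homomorphism-closed class with monotone formulas of polynomial size is existential positive.
\item \emph{Constant depth.} For each depth and exponent $c$ there is a $d$ such that distance-$d$ connectivity has no circuits of that depth and size $O(n^c)$. This holds even when consecutive layers are joined by perfect matchings \cite{BIP}. Such inputs become instances satisfying our promise once the end layers are restricted to $s$ and $t$ as above. So a homomorphism-closed class in non-uniform $\AC$ is existential positive (compare \cite{Ros17}).
\end{itemize}

We also recover Rossman's theorem directly from Hanf locality \cite{Lib}. Take $n=2$. Let $H$ consist of two disjoint paths, one running from layer $0$ to layer $d$ and one from layer $1$ to layer $d-1$. Let $H'$ consist of two disjoint paths, running from $0$ to $d-1$ and from $1$ to $d$. Colour the vertices by their layers. Given $q$, these coloured graphs are Hanf-equivalent for sufficiently large $d$, and so agree on sentences of rank $q$. Duplicator's strategy lifts to $\Xs\otimes_fH$ and $\Xs\otimes_fH'$ by keeping first components fixed. Since $H$ is positive and $H'$ is negative, $\Conn_d\not\le\KK$ for any class $\KK$ definable with rank $q$.

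\section{The pebbling comonad and polynomial time}

We begin with the main source of positively axiomatizable classes. The argument is a standard use of compactness.

\begin{proposition}\label{prop:ESO}
If an existential second-order sentence $\Phi$ is preserved under homomorphisms between arbitrary structures, then its class of finite models is positively axiomatizable.
\end{proposition}
\begin{proof}
Let the finite structure $\Bs$ satisfy all existential positive consequences of $\Phi$. By compactness, $\Phi$ has a possibly infinite model $\mathscr{M}$ which falsifies every existential positive sentence false in $\Bs$. Every finite substructure of $\mathscr{M}$ then maps to $\Bs$. Since $\Bs$ is finite, $\mathscr{M}\to\Bs$, and so $\Bs\models\Phi$.
\end{proof}

\subsection{Eliminating patterns}

A homomorphism $\pi:\Xs\to\As$ \emph{splits over} a substructure $\Fs$ of $\As$ if there is a homomorphism $s:\Fs\to\Xs$ such that $\pi s$ is the inclusion.

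\begin{proposition}\label{prop:split}
Let $\KK$ be homomorphism-closed and $\As\in\KK$. There is a homomorphism $\Xs\to\As$, with $\Xs\in\KK$, which splits only over substructures $\Fs$ such that $\Sub(\Gf(\Fs))\le\KK$.
\end{proposition}
\begin{proof}
Start from the identity of $\As$, and treat in turn the substructures $\Fs$ with $\Sub(\Gf(\Fs))\not\le\KK$. Suppose we have reached $\pi:\Xs\to\As$ with $\Xs\in\KK$. Let $f:X\pto F$ be the restriction of $\pi$ to $\pi^{-1}(F)$. Proposition~\ref{prop:step} gives an instance $H$ over $\Gf(\Fs)$ with no solution, such that $\Xs':=\Xs\otimes_fH\in\KK$. We replace $\pi$ by the composite $\Xs'\to\Xs\to\As$.

If $s$ split this composite over $\Fs$, the second components of the elements $s(a)$, for $a\in F$, would form a solution of $H$. A splitting over a substructure treated earlier would project to a splitting of $\pi$. So neither exists.
\end{proof}

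The next result holds for all homomorphism-closed classes, positively axiomatizable or not.

\begin{theorem}\label{thm:witness}
Let $\KK$ be homomorphism-closed. Let $\varphi$ be an existential positive sentence true throughout $\KK$, with $N\ge1$ quantifiers in prenex form. For every $\As\in\KK$ there is a model $\Fs$ of $\varphi$ with at most $N$ elements, such that $\Fs\to\As$ and $\Sub(\Gf(\Fs))\le\KK$.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:split} $N$ times, obtaining homomorphisms
\[
\Xs_N\to\cdots\to\Xs_1\to\Xs_0=\As
\]
between members of $\KK$. Since $\Xs_N\models\varphi$, some substructure $\Fs_N$ of $\Xs_N$ with at most $N$ elements satisfies $\varphi$. Let $\Fs_j$ be the substructure of $\Xs_j$ formed by the images of the elements and tuples of $\Fs_N$. Each $\Fs_j$ satisfies $\varphi$ and maps to $\As$.

We have $N\ge|F_N|\ge\cdots\ge|F_0|\ge1$, so $|F_{j+1}|=|F_j|$ for some $j$. The map $\Fs_{j+1}\to\Fs_j$ is then bijective on elements and surjective on tuples, and hence an isomorphism. Its inverse splits $\Xs_{j+1}\to\Xs_j$ over $\Fs_j$. Therefore $\Sub(\Gf(\Fs_j))\le\KK$.
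\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
Suppose that every graph $G$ with $\Sub(G)\le\KK$ has tree-width less than $k$. Let $\varphi$ be an axiom of $\KK$, with $N$ quantifiers in prenex form. Let $\varphi'$ be the disjunction of the canonical queries of those models of $\varphi$ which have at most $N$ elements and tree-width less than $k$. Then $\varphi'$ can be written with $k$ variables, and it implies $\varphi$. By Theorem~\ref{thm:witness}, it is true throughout $\KK$. So the sentences $\varphi'$ axiomatize $\KK$.

To see that (1) and (2) are incompatible, we use the Cai-F\"urer-Immerman construction \cite{CFI,DR} in the following form. For each $m$, every graph $G$ of sufficiently large tree-width has a solvable instance $H$ and an unsolvable instance $H'$ which, as graphs coloured by the vertices of $G$, are equivalent in $m$-variable counting logic. Duplicator's colour-preserving bijections between $H$ and $H'$ induce bijections between $\Xs\otimes_fH$ and $\Xs\otimes_fH'$, so these structures are equivalent too. Thus (2) fails for every class invariant under this equivalence. Any class satisfying (1) is invariant, with $m=k$.
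\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:P}]
Part (2) follows from the last paragraph. For the other parts we use the fact that, if $G'$ is a minor of $G$, then $\Sub(G')$ is a projection of $\Sub(G)$ with the same $n$ \cite{LRR}. Deleted edges are given the complete relation, and contracted edges the equality relation.

(1) We follow \cite{Gro}. Suppose that $\KK$ is in polynomial time and that case (2) of Theorem~\ref{thm:P} holds. Graphs of unbounded tree-width contain every grid as a minor \cite{RS}. So there is a $c$ such that, for every $m$, the problem $\Sub$ for the $m\times m$ grid can be solved in time $O(n^c)$.

The $m$-clique problem on $n$ vertices reduces to this problem with size $n^2$. The grid point $(i,j)$ chooses a pair of vertices, equal if $i=j$ and adjacent otherwise. Neighbours in a row must agree on the first vertex, and neighbours in a column on the second. So $m$-clique can be solved in time $O(n^{2c})$ for every $m$. Finally, $3$-colourability of a graph with $v$ vertices reduces to $m$-clique on at most $m3^{\lceil v/m\rceil}$ vertices, by dividing the vertices into $m$ blocks and listing the proper colourings of each block. It could therefore be solved in time $O(2^{\epsilon v})$ for every $\epsilon>0$. This contradicts the Exponential Time Hypothesis \cite{IPZ}.

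(3) Suppose first that the graphs $G$ with $\Sub(G)\le\KK$ have tree-depth at most $k$. The proof of Theorem~\ref{thm:P}, with tree-depth in place of tree-width, gives existential positive axioms of quantifier rank at most $k$. There are finitely many of these up to equivalence, so $\KK$ is existential positive.

Otherwise, these graphs contain arbitrarily long paths. Since $\KK$ is in logspace, there is a $c$ such that $\Sub$ for each fixed path has branching programs of size $O(n^c)$. The same then holds for directed reachability within distance $d$, for every $d$. Sizes of branching programs multiply under substitution. So the iteration in the proof of Corollary~\ref{cor:NC} gives branching programs of size $n^{o(\log n)}$ for directed reachability.
\end{proof}

\section{Further Directions}

\textbf{Uniform hardness.} Theorem~\ref{thm:EF} gives a separate reduction for each $d$, with no bound on the size of $\Xs$ in terms of $d$. It therefore does not assert logspace-hardness, which \cite{LT,DW} obtain for their classes of templates. One may ask whether logspace-hardness holds for every homomorphism-closed class which is definable in monadic second-order logic but is not existential positive.

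\medskip\noindent\textbf{The resource parameter.} Connectivity within distance $d$ needs quantifier rank about $\log_2 d$, while our upper bound on the level $k$ is $d^2$. We have not tried to close this gap.

\medskip\noindent\textbf{Finite-variable logic.} Homomorphism-closed queries of least fixed-point logic need not be definable in Datalog \cite{DK}. We do not settle whether every homomorphism-closed class definable in finite-variable infinitary logic, without counting, is closed under the coKleisli morphisms of some $\Pk$. Corollary~\ref{cor:P}(2) answers this only for positively axiomatizable classes.

\subsection*{Concluding remarks}

Both dichotomies follow one pattern. Each reduction that fails supplies a closure property of the class. Iterating the closure property unravels any member into another member, and the unravelling is then recognized as being governed by a game comonad. For $\Ek$ the whole structure factors through the comonad after two rounds. For $\Pk$ this happens only locally, which is why axiomatizability is needed. It would be interesting to know which other computational problems single out a comonad in this way.

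\end{document}
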